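\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,fullpage}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{re}[theo]{\sc Remark}
\numberwithin{equation}{section}

\title[Isomorphism of affine surfaces]{The isomorphism problem for normal affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm which decides whether two normal affine surfaces over $\overline{\Q}$ are isomorphic. We also show that any two standard completions of a Gizatullin surface are joined, up to isomorphism, by fibred modifications and a bounded number of reversions.
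\end{abstract}

\maketitle

\section{Introduction}

Let $S$ and $S'$ be two varieties over $k=\overline{\Q}$, given by equations. The \emph{isomorphism problem} asks for an algorithm which decides whether $S\cong S'$. It was posed by Totaro, see \cite[\S12]{Po}, and also by Arapura, see \cite[\S1]{Ya}. For affine varieties it is the isomorphism problem for finitely generated commutative $k$-domains. When an isomorphism exists, an exhaustive search finds it, so the difficulty is to know when to stop searching. An isomorphism of affine surfaces need not extend to given projective models, and the isomorphisms may form infinitely many families, or a family of infinite dimension.

The problem was solved for smooth projective curves of genus other than one in \cite{BGGP}, and for varieties of general type by Totaro \cite[Remark 12.3]{Po}. Yasuda \cite{Ya} solved it for reduced quasi-projective curves, for smooth projective varieties with big canonical or anticanonical class, and for K3 surfaces with finite automorphism group. Truong \cite{Tr} treated maps whose degree is bounded in advance. The related problem of deciding whether one variety embeds into another is unsolvable \cite{KC}, \cite{Ko}. For affine surfaces there are classifications of particular families, see e.g.\ \cite{BD1}, \cite{BD2}, \cite{CH}, but we know of no earlier general algorithm, even in the smooth case. Here we solve the problem for all normal affine surfaces. The structure theory of their boundaries, due to Gizatullin \cite{Gi}, Flenner, Kaliman and Zaidenberg \cite{FKZ}, and Blanc and Dubouloz \cite{BD1}, is the basis of the proof.

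All surfaces are irreducible. A \emph{completion} $(X,D)$ of a normal affine surface $S$ is a normal projective surface $X\supset S$ which is smooth along $D=X\setminus S$, and such that $D$ has simple normal crossings. The \emph{weights} of $D$ are the self-intersection numbers of its components. A completion is \emph{standard} if $D=F+C+E_1+\dots+E_r$ is a chain of rational curves, in this order, with $F^2=0$, $C^2=-1$ and $E_i^2\le -2$. Surfaces with such a completion are called \emph{Gizatullin surfaces}. Their standard completions are related by two kinds of birational maps, \emph{fibred modifications} and \emph{reversions}, which we recall in Theorem \ref{t:BD}. We prove:

\begin{theo}\label{main}
Let $S$ be a normal affine surface over $\overline{\Q}$.
\begin{enumerate}
\item[(a)] There is an algorithm which, given $S$ and a second normal affine surface $S'$, decides whether $S\cong S'$, and finds an isomorphism if there is one.
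\item[(b)] Suppose that $S$ has a standard completion $(X,D)$, and let $\rho$ be the Picard number of the minimal resolution of $X$. Then every standard completion of $S$ is isomorphic, as a pair, to one obtained from $(X,D)$ by fibred modifications and at most $8\rho+9$ reversions.
\end{enumerate}
\end{theo}

\begin{re}
Blanc and Dubouloz \cite{BD1} attach to a Gizatullin surface a connected graph. Its vertices are the classes of $\A^1$-fibrations and its edges are given by reversions. This graph can be infinite, and even uncountable over $\C$ \cite{BD2}. Point (b) says that its diameter is at most $8\rho+9$.
\end{re}

\begin{re}\label{r:ex}
The least degree of an isomorphism cannot be bounded in terms of the degrees of the equations alone. For $a\in k^*$, consider the smooth surface
\[
S_a=\{(t,y,z)\in\Gm\times\A^2 \mid (t-1)(t-2)z=y\,(y-1-(a-1)(t-1))\}.
\]
An isomorphism $S_a\to S_{a'}$ sends $t$ to $t$ or $2/t$, and $y$ to $\lambda t^ny+w(t)$. Comparing the reducible fibres over $t=1,2$, one finds that $S_a\cong S_{a'}$ if and only if $a'=\pm 2^n a^{\pm1}$ for some $n\in\Z$. Thus the set of $a$ with $S_a\cong S_1$ is not constructible, whereas the existence of an isomorphism of bounded degree is a constructible condition. This is why heights of algebraic points enter the proof, through Lemma \ref{l:rel}.
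\end{re}

\section{Proof of Theorem \ref{main}}

We use freely the usual effective operations over $k$: elimination, normalization, resolution of surface singularities, blow-ups and contractions, and the computation of intersection numbers and Riemann--Roch spaces. An object which is known to exist, and whose defining property can be checked, is found by search. In particular, in (a) it suffices to decide existence. The results quoted below over $\C$ hold over $k$ by the Lefschetz principle. For $\P^1$-fibrations of surfaces we refer to \cite{Mi}.

Any two completions of $S$ are dominated by a third, through blow-ups of points of the boundary. The boundary $D=\sum D_i$ is connected and carries an ample divisor $H=\sum a_iD_i$ with all $a_i>0$. By Nakai's criterion, the same coefficients give an ample divisor on every completion with the same weighted dual graph.

\begin{defi}
For a component $E$ of $D$ put $\beta(E)=E\cdot(D-E)$. We call $E$ \emph{branching} if it is irrational or $\beta(E)\ge3$. A \emph{twig} is a chain $G_1+\dots+G_r$ of rational components with $\beta(G_1)=1$ and $\beta(G_i)=2$ for $i>1$. The completion is \emph{tight} if $D$ is not a chain of rational curves and all weights in its twigs are at most $-2$.

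A blow-up is \emph{inner} if its centre is a double point of the boundary. A divisor is \emph{inner for $X$} if it is a boundary component of a completion obtained from $X$ by inner blow-ups.

A \emph{fibration} of $S$ is a surjective morphism onto a smooth \emph{affine} curve whose general fibre is $\A^1$, or whose general fibre is $\Gm$.
\end{defi}

\begin{theo}[\cite{Gi}, \cite{Du}]\label{t:Giz}
A normal affine surface which has two $\A^1$-fibrations with different general fibres has a completion whose boundary is a chain of rational curves.
\end{theo}

The next lemma tells when a search can be stopped.

\begin{lem}\label{l:bound}
Let completions $(X,D)$ of $S$ and $(X',D')$ of $S'$ and an integer $\ell$ be given. Assume that, if $S\cong S'$, then some isomorphism has the following property: every component of $D'$ appears in the boundary after at most $\ell$ blow-ups and contractions starting from $X$, and likewise with $X$ and $X'$ exchanged. Then one can decide whether $S\cong S'$.
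\end{lem}

\begin{proof}
Let $c$ bound the pole orders of the coordinate functions of $S$ along $D$, and those of $S'$ along $D'$. A blow-up at most doubles the largest pole order. Hence the components of such an isomorphism and of its inverse lie in $H^0(X,2^\ell cD)$ and $H^0(X',2^\ell cD')$. Their existence amounts to the solvability over $k$ of an explicit finite system of polynomial equations.
\end{proof}

The following is a form of known results on weighted graphs, see \cite{FKZ}, \cite{PZ}. We include a proof.

\begin{lem}\label{l:tight}
Suppose that $S$ has a tight completion $(X,D)$. Then $S$ has no $\A^1$-fibration. If $(X',D')$ is another tight completion of $S$, then some completion is obtained from both $X$ and $X'$ by inner blow-ups.
\end{lem}

\begin{proof}
Let $(Z,D_Z)$ dominate $X$. There is a factorization $Z\to Z_0\to X$, where $Z_0\to X$ consists of inner blow-ups and $Z\to Z_0$ contracts exactly the components which are not inner, to smooth points of the boundary. For a component $V$ of $D_Z$, a \emph{branch at $V$} is a connected component of $D_Z-V$. Call a branch $T$ \emph{superfluous} if some morphism of completions contracts exactly $T$. Then $T\cdot V=1$, and $T$ is a tree of rational curves which disappears by successive contractions of $(-1)$-curves with $\beta\le2$. We claim that
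\begin{equation}\label{e:sup}
\text{a component of $D_Z$ is not inner for $X$ if and only if it lies in a superfluous branch.}
\end{equation}
The one-dimensional fibres of $Z\to Z_0$ are superfluous, which gives one implication. Conversely, suppose that a superfluous branch $T$ at $V$ contains an inner component. For a configuration $G$ of curves, put $d(G)=\det(-G_i\cdot G_j)$. This number is unchanged when $G$ is replaced by its preimage under a blow-up of a point of $G$. It equals $1$ if $G$ contracts to a smooth point, and it is at least $2$ for a twig of $D$.

Suppose first that $T$ contains a branching component of $D$, and let $W$ be one which is farthest from $V$. It is rational, so at least two branches at $W$ which do not contain $V$ are preimages of twigs of $D$. When $W$ is contracted, we have $\beta(W)\le2$ and $W$ is still joined to $V$. So one of these two branches has already been contracted to a smooth point. This contradicts $d\ge2$.

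Suppose now that $T$ contains no branching component of $D$. Then $V$ is inner. Otherwise $T$ would contain all the inner components, which form a connected set, and $D$ would be a rational chain. The inner components of $T$ therefore form a twig $T_0$ of $Z_0$, and $d(T_0)=d(T)=1$. This twig starts at the first curve $G_1$ of a maximal twig $G_1+\dots+G_r$ of $D$, attached to a branching component $G_{r+1}$. For an inner divisor $E$ between $G_1$ and $G_{r+1}$, let $\delta(E)$ be the value of $d$ on the part of the chain which precedes $E$. It does not depend on the inner blow-up used. We have $\delta(G_1)=1$ and $\delta(G_i)\ge2$ for $i\ge2$. The exceptional curve over the intersection of two neighbours $E,E'$ has $\delta=\delta(E)+\delta(E')$. Since $V\neq G_1$, we get $d(T_0)=\delta(V)\ge2$, a contradiction. This proves \eqref{e:sup}.

If $Z$ dominates both $X$ and $X'$, then by \eqref{e:sup} the surface $Z_0$ is the same for both. This is the second assertion. Suppose finally that $S$ has an $\A^1$-fibration, and choose $Z$ on which it extends to a $\P^1$-fibration. Then $D_Z$ contains a full fibre $\Phi$ and exactly one horizontal component $C$, which is a section. Blow up $C\cap\Phi$. The exceptional curve $V$ has multiplicity one in the new fibre, so the rest of this fibre is a superfluous branch at $V$. By \eqref{e:sup}, all components of $\Phi$ are exceptional over $X$. This contradicts $\Phi^2=0$.
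\end{proof}

\begin{lem}\label{l:classes}
Every normal affine surface $S$ belongs to exactly one of the following classes.
\begin{enumerate}
\item[(I)] $S$ has a standard completion.
\item[(II)] $S$ has no standard completion and has exactly one $\A^1$-fibration.
\item[(III)] $S$ has a tight completion with a branching component.
\item[(IV)] $S$ has a completion whose boundary is a cycle of rational curves.
\end{enumerate}
One can compute the class, together with the completion or fibration in question.
\end{lem}

\begin{proof}
A standard completion gives an $\A^1$-fibration over $\A^1$, by the pencil $|F|$, and a cycle is tight. So the classes are disjoint by Lemma \ref{l:tight}.

Start with any completion, and contract $(-1)$-curves of the boundary as long as the result is a completion. Call the outcome $(X,D)$. If it is tight, we are in class (III) or (IV). Otherwise $D$ has a twig with a non-negative weight, or $D$ is a rational chain. In the latter case it also has a non-negative weight, since it is not negative definite. Blow-ups reduce this weight to $0$. The elementary transformations $(a,0,b)\mapsto(a\pm1,0,b\mp1)$ then make its neighbour a $0$-curve, and so on. We reach a completion with a rational boundary component $F$ such that $F^2=0$ and $\beta(F)=1$, and these operations can be chosen to keep a chain a chain. The curve $F$ is a fibre of a $\P^1$-fibration. Its neighbour $C$ is a section and the rest of the boundary is vertical. This gives an $\A^1$-fibration of $S$.

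Suppose that the boundary is a chain $F+C+E$. Every complete curve meets the boundary, so a fibre disjoint from $F+E$ is integral, hence smooth. If $E$ is a full fibre, it follows that $S\cong\Gm\times\A^1$. This surface has only one $\A^1$-fibration, with base $\Gm$, so it is in class (II). Otherwise $E$ is empty or negative definite. Contracting $(-1)$-curves in $E$, and adjusting $C^2$ by elementary transformations at $F$, we get a standard completion.

Suppose that $D$ is not a rational chain. We claim that no completion of $S$ has a rational chain as boundary, so that $S$ is in class (II) by Theorem \ref{t:Giz}. If there were one, $D$ would be a tree of rational curves, with a component $W$ such that $\beta(W)\ge3$. In passing from a common blow-up to the chain, the preimage of some branch of $D$ at $W$ would be contracted entirely while $W$ is still present. This branch would be superfluous in $X$, contrary to the choice of $(X,D)$.
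\end{proof}

To prove (a) we may now assume that $S$ and $S'$ are in the same class.

\medskip\noindent\textbf{Class (I) and the proof of (b).}
We use the following results of Blanc and Dubouloz. A map between standard completions means a birational map which is an isomorphism off the boundaries. It is \emph{fibred} if it respects the pencils $|F|$, and a fibred map which is not biregular is a fibred modification.

\begin{theo}[{\cite[\S\S1--3]{BD1}}]\label{t:BD}
Let $(X,D)$ be a standard completion and let $Y$ be the minimal resolution of $X$.
\begin{enumerate}
\item[(i)] There is a birational morphism $Y\to\F_1$ which sends $F$ to a fibre and $C$ to the negative section. In coordinates $(x,y)$ on $\A^2=\F_1\setminus(F\cup C)$, it consists of blow-ups over the line $x=0$. The fibred maps are the lifts of those triangular automorphisms of $\A^2$ which match the blown-up points of the source and the target.
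\item[(ii)] For each $p\in F\setminus C$ there is a map to a standard completion, the reversion with centre $p$, which reverses the order of the weights $E_i^2$. It is obtained by blowing up $p$, and then making inner blow-ups and contractions in a pattern which depends only on the weights. Its inverse is a reversion.
\item[(iii)] Every map between standard completions is a composition of fibred maps and reversions.
\end{enumerate}
\end{theo}

Let $N=\rho-2$ be the number of blow-ups in (i). By (iii), it is the same for all standard completions of $S$. Define a \emph{shift} as follows. First, $N$ times in succession, blow up $F\cap C$ and contract $F$, the exceptional curve becoming the new $F$. Then, $N$ times in succession, blow up any point of $F\setminus C$ and contract $F$. The result is a standard completion with the same weights. The identity is a shift, and so is the inverse of a shift.

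\begin{lem}\label{l:shift}
If two standard completions are joined by a fibred map, then the second is isomorphic to a shift of the first.
\end{lem}

\begin{proof}
For $N=0$ both are $(\F_1,F+C)$. For $N>0$ the map is the lift of
\[
\Psi(x,y)=(ax,\ by+p_0(x)+x^Nq(x)),\qquad \deg p_0<N.
\]
Put $\xi_0=b^{-1}q(x)\partial_y$. If $\xi_i$ is a regular vector field on the $i$-th blow-up of $\A^2$, then $x\xi_i$ vanishes at the next centre, and so lifts to a regular field $\xi_{i+1}$. Thus $x^N\xi_0=x^{N-i}\xi_i$ vanishes at each of the $N$ centres. Its flow lifts to the blown-up plane and preserves every component of the fibre over $x=0$. Composing $\Psi$ with the flow at time $-1$, we may assume that $q=0$. Then $\Psi$ extends to an isomorphism $\F_{N+1}\to\F_{N+1}$. That is, our map becomes biregular after the first half of a shift has been made on both sides.
\end{proof}

A \emph{step} is a shift, followed by a reversion, followed by a shift. For a standard completion $P$, let $R^j(P)$ be the set of isomorphism classes of pairs reached from $P$ in $j$ steps. The inverse of a step is a step, so $R^j(P)\subset R^{j+2}(P)$. By Theorem \ref{t:BD} and Lemma \ref{l:shift}, every standard completion of $S$ lies in some $R^j(P)$. Put $h=2N+6$. Since $4h+1=8\rho+9$, point (b) follows from:

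\begin{lem}\label{l:diam}
If $Q\in R^{2i}(P)$ for some $i$, then $Q\in R^{4h}(P)$.
\end{lem}

\begin{proof}
We adapt the classical argument on groups generated by irreducible subsets \cite[I.2.2]{Bo}. A step depends on the successive choice of $2N+1$ points, each on an affine line $F\setminus C$. Hence the sequences of $2j$ steps starting from $P$ are parametrized by an irreducible variety $T_j(P)$, and $T_{j+1}(P)\to T_j(P)$ is a tower of $\A^1$-bundles. Making the blow-ups and contractions in families, we get over $T_j(P)$ a flat projective family of standard completions, all with the weights of $P$. The same holds for $Q$.

We consider only $j\le h+i+1$. Fix the coefficients of the ample boundary divisor $H$. Choose $m$ such that $mH$ is very ample and has no higher cohomology on all members of these finitely many families. The families are connected and share members, so the Hilbert polynomials of $X$ and of $D$ are the same throughout. Let $\mathcal H$ be the corresponding product of two Hilbert schemes, and let $\Gamma$ be the projective linear group acting on it. Let $Z_j(P)\subset\mathcal H$ be the set of all embeddings by $|mH|$ of members of $R^{2j}(P)$. It is the image of a principal $\Gamma$-bundle over $T_j(P)$. So it is constructible and irreducible, and $Z_j(P)\subset Z_{j+1}(P)$. We have
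\begin{equation}\label{e:dim}
\dim\Gamma-6\ \le\ \dim Z_j(P)\ \le\ \dim\Gamma+2N.
\end{equation}
Indeed, a connected algebraic group of automorphisms of $X$ lifts to $Y$ and descends to $\F_1$, whose automorphism group has dimension $6$. This gives the first inequality. By Theorem \ref{t:BD}(i), which holds over any field, the pair at the geometric generic point of $Z_j(P)$ comes from $N$ blow-ups of $\F_1$, and we may take $F$ to be a fixed fibre. So this pair has a model over a field of transcendence degree at most $2N$ over $k$. This gives the second inequality.

Suppose that $Z_j(P)$ is dense in $Z_{j+1}(P)$. Then a general member of the family $T_{j+1}(P)$ lies in $R^{2j}(P)$. Hence a general member of $T_{j+2}(P)$ lies in $R^{2j+2}(P)$, so $Z_{j+1}(P)$ is dense in $Z_{j+2}(P)$. By \eqref{e:dim}, the closures of the $Z_j(P)$ are therefore constant for $j\ge h$. The same is true for $Q$. Now
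\[
Z_h(Q)\subset Z_{h+i}(P),\qquad Z_h(P)\subset Z_{h+i}(Q).
\]
Thus the constructible sets $Z_h(P)$ and $Z_h(Q)$ have the same closure, and they meet. Some pair is then reached in $2h$ steps both from $P$ and from $Q$.
\end{proof}

The number of blow-ups and contractions in $4h+1$ steps is computable from $N$ and the weights. So Lemma \ref{l:bound} gives (a) for class (I).

\medskip\noindent\textbf{Class (II).}
Here every isomorphism respects the $\A^1$-fibrations, so (a) follows from the next lemma. Its $\Gm$ case will serve for class (III).

\begin{lem}\label{l:fib}
Given fibrations $\pi:S\to B$ and $\pi':S'\to B'$, one can decide whether there are isomorphisms $\phi:S\to S'$ and $\gamma:B\to B'$ with $\pi'\phi=\gamma\pi$.
\end{lem}

\begin{proof}
Put $K=k(B)$, $A=\cO(S)$ and $R=A\otimes_{\cO(B)}K$. The generic fibre has genus zero and one or two geometric punctures. If they are rational over $K$, then $R=K[y]$ or $R=K[y,y^{-1}]$. Otherwise they are conjugate over a quadratic extension of $K$, and we say that $\pi$ is twisted. We may assume that $\pi$ and $\pi'$ are of the same kind. In the twisted case we replace $B$ and $S$ by their normalizations after this extension, and likewise $B'$ and $S'$. Then $R=K[y,y^{-1}]$, and the Galois involution $\iota$ acts by $\iota(y)=c/y$, with $c\in K^*$ and $\iota(c)=c$. The isomorphisms to be found are now those which commute with the involutions.

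\smallskip\noindent\emph{Local conditions.}
Suppose that $B=B'$, and regard $A'=\cO(S')$ as a second subring of $R$. Consider the $K$-automorphisms $g=(u,w):y\mapsto uy+w$ of $R$, where $w=0$ if $y$ is invertible. For $b\in B$, let $t$ be a local parameter and let $A_b=A\otimes_{\cO(B)}\cO_{B,b}$. Let $R_d\subset R$ be the $K$-span of the monomials $y^i\in R$ with $|i|\le d$. Take $d\ge1$ so large that $R_d$ contains generators of $A$ and of $A'$ over $\cO(B)$.

The module $\Lambda=A_b\cap R_d$ spans $R_d$, and it is finitely generated over $\cO_{B,b}$. Indeed, $\hat A=A_b\otimes\hat\cO_{B,b}$ is a noetherian domain in which $t$ is not a unit, so $\bigcap t^n\hat A=0$. Thus $\hat A\cap(R_d\otimes k((t)))$ contains no $k((t))$-line, and is therefore bounded. To compute a basis of $\Lambda$, start with any basis of $R_d$ contained in $A_b$. As long as a non-zero $k$-linear combination of the basis lies in $tA_b$, divide it by $t$ and exchange it for one of the elements which occur in it. This process stops, and it stops at a basis of $\Lambda$. Define $\Lambda'$ in the same way.

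Since $g$ preserves $R_d$, we have $g(A'_b)=A_b$ if and only if $g(\Lambda')=\Lambda$. This means that the matrices of $g$ and $g^{-1}$, in the bases of the two lattices, have entries in $\cO_{B,b}$. In the monomial basis, these matrices have entries in $\Z[u^{\pm1},w]$, among which are $u$, $u^{-1}$ and $w$. So the condition gives a computable bound for $|\ord_b u|$ and a computable lower bound for $\ord_b w$. Within these bounds, it is an explicit constructible condition on finitely many Laurent coefficients of $u$ and $w$.

Let $U_b$ be the set of $u\in K^*$ such that $g(A'_b)=A_b$ for some $g=(u,w)$. It is empty or a coset of a subgroup of $K^*$. The order is bounded on this subgroup, so the subgroup lies in $\cO_{B,b}^*$. By the above, it is the preimage of a constructible, hence closed, subgroup $H_b$ of $J_b=(\cO_{B,b}/t^m)^*$, for some $m$. All these data are computable.

\smallskip\noindent\emph{The case of a given $\gamma$.}
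Identify $B$ with $B'$ by $\gamma$, which must commute with the involutions in the twisted case. If $y$ is invertible, we make two trials, replacing the coordinate $y'$ of $S'$ by $1/y'$ in the second. It then remains to decide whether $g(A')=A$ for some $g=(u,w)$. In the twisted case $g$ must also satisfy $u\,\iota(u)=c'/c$.

Outside a computable finite set $\Sigma\subset B$, both $A_b$ and $A'_b$ are equal to $\cO_{B,b}[y]$, or to $\cO_{B,b}[y^{\pm1}]$. There $U_b=\cO_{B,b}^*$ and any regular $w$ will do. Since $B$ is affine, finitely many Laurent coefficients of $w$ at the points of $\Sigma$ can be prescribed by a function regular on $B\setminus\Sigma$. So $w$ causes no obstruction, and we need only find $u\in\bigcap_b U_b$ which satisfies the norm condition, if there is one.

We may assume that no $U_b$ is empty. Then the divisor $\Delta$ of $u$ on $B$ is prescribed. Let $\bar B$ be the smooth completion of $B$. Apply Lemma \ref{l:rel} below to the classes in $\Pic\bar B$ of $\Delta$ and of the points of $\bar B\setminus B$. This decides whether $\Delta$ is the divisor on $B$ of a function $u_0$, and it gives a basis $\epsilon_1,\dots,\epsilon_s$ of $\cO(B)^*/k^*$. Write $u=u_0\epsilon$ with
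\[
\epsilon\in\cO(B)^*=k^*\times\Z^s\subset\Gm\times\Ga^s.
\]
The norm condition is impossible unless $c'/(c\,u_0\,\iota(u_0))$ is a unit, and in that case it prescribes $\epsilon\,\iota(\epsilon)$. Consider the homomorphism
\[
\psi:\cO(B)^*\longrightarrow J=\prod_{b\in\Sigma}J_b\times(\Gm\times\Ga^s)
\]
given by the jets of $\epsilon$ and by $\epsilon\,\iota(\epsilon)$. The last factor is omitted in the untwisted case. Our conditions say that $\psi(\epsilon)$ lies in a given coset $zH_0$ of the subgroup $H_0=\prod H_b\times\{1\}$. The restriction of $\psi$ to $k^*$ is algebraic, so $H_1=H_0\,\psi(k^*)$ is closed. By truncated logarithms, $J$ is a product of copies of $\Gm$ and $\Ga$. Bases of the multiplicative and additive characters which are trivial on $H_1$ identify $J/H_1$ with another such product. We must decide whether the image of $z$ in it lies in the group generated by the images of the $\psi(\epsilon_i)$. This is done by Lemma \ref{l:rel}.

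\smallskip\noindent\emph{The choice of $\gamma$.}
Let $B^\circ$ be the set of $b\in B$ such that some $g$ carries $A_b$ to $\cO_{B,b}[y]$, or to $\cO_{B,b}[y^{\pm1}]$. It is cofinite and computable, and $\gamma$ must map it onto $B'^\circ$. Unless $B^\circ$ is $\A^1$ or $\Gm$, there are only finitely many isomorphisms $B^\circ\to B'^\circ$. They can be listed, since they permute the punctures and so have bounded pole orders. We try each one which extends to $B\to B'$.

Suppose that $B^\circ$ is $\A^1$ or $\Gm$, with coordinate $t$, and that $(B',B'^\circ)\cong(B,B^\circ)$. Since $\Pic B^\circ=0$, the preceding argument lets us choose $y$ so that $S$ is a product over $B^\circ$. We do the same for $S'$. There are two possibilities.

If $B=B^\circ$, the fibration is trivial, which settles the untwisted case. In the twisted case we may assume that $\iota(t)=-t$ or $\iota(t)=1/t$. The invariant unit $c$ is a constant times an even power of $t$ in the first case, and a constant in the second. So $c=v\,\iota(v)$ for a unit $v$, and replacing $y$ by $y/v$ gives $c=1$. The answer then depends only on whether $(B,\iota)\cong(B',\iota')$.

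Otherwise $B=\A^1$ and $B^\circ=\A^1\setminus\{0\}$. An isomorphism has the form $t'=\alpha t$, $y'=\lambda t^ny^{\pm1}+w(t)$, with $w\in k[t,t^{-1}]$. The substitution $t\mapsto\alpha t$ does not change orders at $0$, so the bounds in the local condition at $0$ are independent of $\alpha$. Hence $|n|$ is bounded and $w$ may be truncated. The local condition and the commutation with $\iota$ become an explicit constructible condition on $\alpha$, $\lambda$ and finitely many coefficients of $w$, and we can test whether it has a solution.
\end{proof}

\medskip\noindent\textbf{Class (III).}
Let $(X,D)$ and $(X',D')$ be tight. Call a boundary component \emph{special} unless it is rational with $\beta=2$. A \emph{segment} is an oriented path $E_0,E_1,\dots,E_{r+1}$ in the dual graph, with $r\ge0$, whose ends are special, possibly equal, and whose other vertices are not special. Attach to it the vectors of $\Z^2$ defined by
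\begin{equation}\label{e:rec}
u_0=(1,0),\qquad u_1=(0,1),\qquad u_{i-1}+u_{i+1}=-E_i^2\,u_i .
\end{equation}
Then $\det(u_i,u_{i+1})=1$. As for toric surfaces, blowing up the point between $E_i$ and $E_{i+1}$ inserts the vector $u_i+u_{i+1}$ and preserves the recursion. So the inner divisors over the segment correspond to the primitive vectors in the successive cones $\langle u_i,u_{i+1}\rangle$. The divisor with vector $au_i+bu_{i+1}$ appears after at most $a+b$ blow-ups. Call the segment \emph{flat} if $u_{r+1}=\pm u_0$.

Suppose that $\phi:S\to S'$ is an isomorphism. By Lemma \ref{l:tight}, $X$ and $X'$ have a common inner blow-up. Thus $\phi$ matches their special components and their segments. On corresponding segments, the two systems of vectors satisfy the same recursion on the common blow-up. So they differ by a matrix $g\in\SL_2(\Z)$ with $gu_0=u'_0$ and $gu_{r+1}=u'_{r'+1}$. In particular, flat segments correspond to flat segments.

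If $D$ has no flat segment, each $g$ is determined by the pair of segments. So the vectors of the components of $D'$, read in the segments of $D$, belong to a computable finite set, and conversely. Lemma \ref{l:bound} applies.

Suppose that $D$ has a flat segment. Its vectors turn through a positive multiple of a straight angle. After inner blow-ups we have $u_j=-u_0$, where the turn from $u_0$ to $u_j$ is exactly one straight angle. Put
\[
\Phi=\sum_{0<i<j}\det(u_0,u_i)\,E_i .
\]
The chain $E_1+\dots+E_{j-1}$ has the weights of a fibre of a toric ruling, so it contracts to a $0$-curve. Thus $\Phi$ is a fibre of a $\P^1$-fibration, and $\Phi\cdot D=2$. This defines a $\Gm$-fibration of $S$, whose base is affine because $\Phi$ lies in the boundary. It depends only on the segment, since further inner blow-ups replace $\Phi$ by its pull-back. Every isomorphism $\phi$ carries it to the fibration of one of the finitely many flat segments of $D'$. Lemma \ref{l:fib} now gives (a) for class (III).

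\medskip\noindent\textbf{Class (IV).}
We may assume that both boundaries have at least three components. Label $D=D_1+\dots+D_n$ cyclically. We use the integral affine structure familiar from the theory of anticanonical pairs. Define $u_i$ for all $i\in\Z$ by \eqref{e:rec}, with $E_i=D_{i\bmod n}$. Lift these vectors to the universal cover $\widetilde V$ of $\R^2\setminus\{0\}$, so that the argument increases by less than a straight angle at each step. Let $\widetilde G$ be the group of lifts to $\widetilde V$ of elements of $\SL_2(\Z)$. This is the braid group on three strands. There is a unique $\mu\in\widetilde G$ with $\mu u_i=u_{i+n}$ for all $i$.

The cones $\langle u_i,u_{i+1}\rangle$ cover $\widetilde V$. Indeed, if the turn from $u_0$ to $u_{mn+1}$ were at most a straight angle, the chain formed by $m$ periods of weights would be negative semidefinite. But repeating the coefficients of $H$ on this chain gives a vector of square $mH^2-2a_1a_n$, which is positive for large $m$. By periodicity, the arguments are unbounded in both directions. It follows that the $\mu$-invariant unimodular subdivisions of $\widetilde V$, of period at least three, correspond to completions of $S$ obtained from $X$ by inner blow-ups and their inverses.

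For each of the two orientations of $D'$, define $\mu'$ in the same way. If $g\in\widetilde G$ satisfies $g\mu g^{-1}=\mu'$, then the vectors $gu_i$ form a $\mu'$-invariant subdivision. It defines a labelled completion $(X',D')^g$ of $S'$ with the weights of $D$. By Lemma \ref{l:tight}, $S\cong S'$ if and only if $(X,D)\cong(X',D')^g$ as labelled pairs, for some orientation and some such $g$.

In braid groups the conjugacy problem is solvable \cite{Ga}, and one can compute finite generating sets of centralizers \cite{Mak}. We treat each orientation separately. If $\mu$ and $\mu'$ are not conjugate, we discard it. Otherwise we replace $(X',D')$ by one of the completions $(X',D')^g$, so that $D$ and $D'$ have the same weights and $\mu'=\mu$. The centralizer $Z(\mu)$ acts on the right on the isomorphism classes of labelled pairs with these weights. We must decide whether $(X,D)$ lies in the orbit of $(X',D')$.

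Isomorphism of two such labelled pairs is decidable, since it is projective equivalence for the embeddings given by a common multiple of $H$. We show below that the orbit is finite. It can therefore be listed, by applying the generators of $Z(\mu)$ and their inverses until no new class appears. This proves (a) for class (IV), subject to Lemmas \ref{l:orbit} and \ref{l:rel}.

\medskip
A \emph{Looijenga pair} $(Y,D)$ is a smooth projective rational surface with a labelled anticanonical cycle. Let $D^\perp\subset\Pic Y$ be the lattice orthogonal to all components of $D$. The \emph{period point} is the restriction map $D^\perp\to\Pic^0(D)=\Gm$.

\begin{theo}[{\cite[Theorem 3.1]{Fr}, \cite[Theorem 1.8 and Lemma 2.13]{GHK}}]\label{t:Tor}
Looijenga pairs with given weights have finitely many deformation types. If a parallel transport between two deformation equivalent Looijenga pairs identifies their period points, then the pairs are isomorphic.
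\end{theo}

\begin{lem}\label{l:orbit}
For a labelled completion $(X,D)$ whose boundary is a cycle of rational curves, the pairs $(X,D)^g$ with $g\in Z(\mu)$ fall into finitely many isomorphism classes.
\end{lem}

\begin{proof}
Let $Y\to X$ be the minimal resolution, and write $H$ also for the pull-back of the ample divisor. By adjunction, $(K_Y+D)\cdot D_i=0$ for all $i$. So $K_Y\cdot H<0$, and $Y$ is birationally ruled. It is rational, for otherwise $D$ would lie in a fibre of the Albanese map, contrary to $H^2>0$. By Riemann--Roch, $K_Y+D$ is equivalent to an effective divisor $G$. Since $G\cdot H=0$, the divisor $G$ is exceptional over $X$. Minimality gives $G^2=K_Y\cdot G\ge0$, so $G=0$. Thus $(Y,D)$ is a Looijenga pair. It determines $(X,D)$, by contraction of all curves disjoint from $D$.

Let $(Y_g,D_g)$ be the Looijenga pair of $(X,D)^g$. Inner blow-ups change neither the lattice $D^\perp$ nor the period point. So we have isometries $\Lambda:=D^\perp\to D_g^\perp$ which preserve the period point. The lattice $\Lambda$ is orthogonal to $H$, hence negative definite.

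Choose a reference pair $(Y_0,D_0)$ in each of the finitely many deformation types. For each $g$, choose a parallel transport from $(Y_g,D_g)$ to the reference pair of its type. It induces an isometry $\Lambda\to D_0^\perp$, and there are only finitely many such isometries. If $g$ and $g'$ give the same reference pair and the same isometry, the resulting parallel transport from $Y_g$ to $Y_{g'}$ identifies the period points. By Theorem \ref{t:Tor}, these two pairs are isomorphic.
\end{proof}

It remains to prove the arithmetic lemma used for class (II). It is well known; see Masser \cite{Mas} for explicit bounds.

\begin{lem}\label{l:rel}
Let $G$ be $(\Gm^a\times\Ga^b)(k)$, or the Picard group of a smooth projective curve over $k$. Given $P_1,\dots,P_r\in G$, one can compute the lattice
\[
L=\{(n_1,\dots,n_r)\in\Z^r\mid n_1P_1+\dots+n_rP_r=0\}.
\]
In particular, one can decide membership in a finitely generated subgroup of $G$.
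\end{lem}

\begin{proof}
Intersections of sublattices of $\Z^r$ are computable. For $\Ga$, and for the degree of divisors, the problem is linear algebra over $\Q$. So we may assume that $G$ is $k^*$ or a Jacobian, and that the points are defined over a given number field. Any proposed relation can be tested, by Riemann--Roch in the case of a Jacobian.

The rank of the group generated by the $P_i$ equals the rank of a real matrix whose entries can be computed to any precision. For $k^*$ it is the matrix of the numbers $\log|P_i|_v$, where $v$ runs over the archimedean places and the places at which some $P_i$ is not a unit. For a Jacobian it is the matrix of the N\'eron--Tate pairing. Searching for non-zero minors gives lower bounds for the rank, and searching for relations gives upper bounds. Both are eventually exact. When they agree, the relations found generate a sublattice $L_0$ of finite index in $L$. Then $L$ lies between $L_0$ and its saturation in $\Z^r$, and only finitely many cosets remain to be tested.

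Finally, $P_1$ lies in the group generated by $P_2,\dots,P_r$ if and only if some element of $L$ has $n_1=1$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
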